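# Convex regularization is minimax optimal over every convex set

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed convex set $K\subset\mathbb R^n$ we construct a norm whose penalized least squares estimator attains the Gaussian minimax risk over $K$ up to a universal constant. One norm works for all dilates of $K$ and all noise levels below the diameter. The proof has two new ingredients. First, optimal transport turns any weighted family of subspaces into a convex penalty with the guarantees of combinatorial model selection. Second, the local entropy of a convex set controls its global entropy once a low-dimensional subspace is removed. We also obtain norms with optimal sample complexity for simultaneously sparse and low-rank matrices, and nearly optimal sample complexity for tensors of low Tucker rank. For star-shaped nonconvex sets, the worst-case price of a convex penalty is exactly one logarithm.

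## 1. Introduction

Jalali, Fazel and Xiao [14] introduced variational Gram functions, a class of convex penalties that contains every squared vector norm. They close by asking how to choose the penalty systematically for a new application, and what sample complexity results. Behind both questions lies a more basic one: **does restricting ourselves to convex penalties cost anything statistically?**

Let $g\sim\gamma=N(0,I_n)$ and observe $Y=\theta+\sigma g$. The minimax risk over $T\subset\mathbb R^n$ is
$$\mathfrak M(T,\sigma)=\inf_{\hat\theta}\sup_{\theta\in T}\mathbb E|\hat\theta(Y)-\theta|^2,$$
where the infimum is over all estimators. A *penalty* is a proper closed convex function $R$. Put
$$\hat\theta_R=\arg\min_x\ \tfrac12|Y-x|^2+\sigma R(x),\qquad \Delta_R(x)=\mathbb E\operatorname{dist}^2\big(g,\partial R(x)\big).$$

It is known that $\Delta_R$ controls both denoising and recovery. For all $\theta$ and $x$ (see [2, 21] and Section 2),
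$$\mathbb E|\hat\theta_R-\theta|^2\le |x-\theta|^2+\sigma^2\Delta_R(x).\tag{1}$$
Moreover, minimizing $R$ subject to at least $(\sqrt{\Delta_R(x)}+t)^2+1$ Gaussian linear measurements of $x$ recovers $x$ exactly, with probability at least $1-e^{-t^2/2}$ [8].

Throughout, $|\cdot|$ is the Euclidean or Frobenius norm, $\|\cdot\|$ is the operator norm, $B$ is the Euclidean unit ball, and $c,C>0$ are universal constants. Let $H(T,r)$ be the logarithm of the least number of closed balls of radius $r$ that cover $T$. The *local entropy* of $T$ is
$$\ell_T(r)=\sup_{x\in\mathbb R^n}H\big(T\cap B(x,2r),\,r\big).$$

### Results

**Theorem 1.** For every nonempty closed convex $K\subset\mathbb R^n$ there is a norm $R$ such that, for all $s,\sigma>0$ with $\sigma\le\operatorname{diam}(sK)$,
$$\sup_{\theta\in sK}\mathbb E|\hat\theta_R-\theta|^2\le C\,\mathfrak M(sK,\sigma).$$

When $\sigma>\operatorname{diam}(sK)$, a constant estimator is rate optimal, and it equals $\hat\theta_R$ for the indicator $R$ of a point. So some convex penalty is rate optimal in every case.

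The two ingredients are of independent interest.

**Theorem 2 (convex model selection).** Let $(V_i)$ be countably many affine subspaces of dimensions $d_i$, with weights satisfying $\sum_i e^{-w_i}\le1$. For every $\eta>0$ there is a penalty $R$ such that
$$\Delta_R(x)\le(2+1/\eta)\,d_i+2(1+\eta)\,w_i\qquad\text{for all }i\text{ and all }x\in V_i.$$
If all $V_i$ are points, the bound can be replaced by $2w_i$. If all $V_i$ are linear, $R$ can be taken to be a norm, at the cost of adding an arbitrarily small constant to the bound.

For example, any $N$ points admit a convex penalty with
$$\mathbb E|\hat\theta_R-\theta|^2\le\min_i|x_i-\theta|^2+2\sigma^2\log N\quad\text{for all }\theta,\sigma.$$
As $N\to\infty$, no estimator can improve the constant $2$ in general [11].

**Theorem 3 (local to global entropy).** Let $K$ be nonempty, closed and convex, with $\ell_K(r)\le k$ and $k\ge1$. Then there is a subspace $V$ with
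$$\dim V\le Ck\qquad\text{and}\qquad H(P_{V^\perp}K,\,6r)\le Ck.$$

The transport construction also handles the two standard examples in which the usual convex relaxations fail.

**Theorem 4.**

(a) Let $1\le r\le\min(s_1,s_2)$. There is a norm $R$ on $\mathbb R^{n_1\times n_2}$ such that every $X$ of rank at most $r$, with at most $s_1$ nonzero rows and $s_2$ nonzero columns, satisfies
$$\Delta_R(X)\le C\Big(r(s_1+s_2)+s_1\log\frac{en_1}{s_1}+s_2\log\frac{en_2}{s_2}\Big).$$

(b) Let $m,p\ge2$ and $1\le r\le p$. There is a norm $R$ on $(\mathbb R^p)^{\otimes m}$ such that every tensor of Tucker rank at most $(r,\dots,r)$ satisfies
$$\Delta_R(X)\le C_m(r^m+pr)\log p,$$
where $C_m$ depends only on $m$.

The bound in (a) matches the minimax rate [28]. The bound in (b) is the number of parameters, up to the logarithm.

Finally, convexity of $K$ cannot be dropped from Theorem 1.

**Theorem 5.** If $T$ is star-shaped with finite diameter $D\ge\sigma$, then
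$$\inf_R\sup_{\theta\in T}\mathbb E|\hat\theta_R-\theta|^2\le C\,\mathfrak M(T,\sigma)\log(2D/\sigma).$$
There are star-shaped sets with $D/\sigma$ arbitrarily large for which the reverse inequality holds up to a universal constant.

These are existence theorems. We do not claim that the penalties can be evaluated in polynomial time. The recovery guarantees hold with high probability for each fixed signal.

### Previous results

*Convex sets.* Neykov [19] characterized $\mathfrak M(K,\sigma)$ by local entropy, following the approach of Le Cam and Birgé. His estimator is a multistage search over packings. Least squares constrained to $K$ can be suboptimal by a polynomial factor [9, 15, 23]. Optimal convex penalties were known for special classes, such as quadratically convex orthosymmetric sets [12] and $\ell_p$ balls [11]. For balls of symmetric norms, Neykov [20] recently came within a factor $\log n$, in polynomial time, using a nonconvex penalty. I know of no earlier optimality result for convex penalties over arbitrary convex sets. Celentano and Montanari [7] show that convex penalties can miss the *exact* asymptotic risk in regression, which is compatible with our results.

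*Families of subspaces.* Bounds of order $d_i+w_i$ are classical for combinatorial model selection [3] and exponential weights [16], and for finite sets also for Q-aggregation [10]. Nonconvex decoders achieve the analogous recovery bounds [4]. None of these methods is least squares with a convex penalty on the signal. Atomic norms [8] give a general recipe without a general optimality guarantee. The search for the best convex regularizer for a model is formulated in [27], which treats sparse and low-rank models.

*Simultaneous structure.* Oymak, Jalali, Fazel, Eldar and Hassibi [22] proved that combinations of the usual sparsity and nuclear norms do no better than one of them alone, and called for new relaxations. Richard, Obozinski and Vert [25] obtained near-optimal bounds for rank-one matrices with flat factors. McRae, Romberg and Davenport [17] obtained optimal rank-one bounds in sparse phase retrieval and sparse PCA. Theorem 4(a) covers every rank.

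For tensors, the sum of nuclear norms needs order $rp^{m-1}$ measurements, and square reshaping achieves $r^{\lfloor m/2\rfloor}p^{\lceil m/2\rceil}$ [18]. For $m=3$, the tensor nuclear norm gives order $r^2p$ [24].

## 2. Preliminaries

We use four standard theorems. The last three can be found in [13].

**Talagrand's inequality for the triangular map** [26, 5]. Let $\nu$ be a probability measure with $d\nu/d\gamma\le e^w$, let $P$ be an orthogonal projection, and let $z\sim\gamma$. There is a map $\mathcal T$ such that $\mathcal T(z)\sim\nu$, $P\mathcal T(z)$ is a function of $Pz$, and $\mathbb E|\mathcal T(z)-z|^2\le2w$. This is the Knothe–Rosenblatt map in an orthonormal basis that begins with a basis of $\operatorname{ran}P$.

**Milman's ellipsoid.** For every convex body $Q\subset\mathbb R^d$, not necessarily symmetric, there is an ellipsoid $\mathcal E$ such that each of $Q,\mathcal E$ is covered by $e^{Cd}$ translates of the other.

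**Johnson–Lindenstrauss.** For any $N\ge2$ vectors $u$ and any integer $m\ge C\log N$, some linear map $\Gamma$ into $\mathbb R^m$ satisfies $|u|/2\le|\Gamma u|\le2|u|$ for all of them.

**Sudakov.** If $N$ vectors $u$ are $\delta$-separated, then $\mathbb E\max_u\langle g,u\rangle\ge c\delta\sqrt{\log N}$.

*Proof of (1).* Write $\hat\theta=\hat\theta_R$ and take $v\in\partial R(x)$. Monotonicity of $\partial R$ gives $\langle Y-\hat\theta-\sigma v,\hat\theta-x\rangle\ge0$. This rearranges to
$$|\hat\theta-\theta|^2-|x-\theta|^2\le2\sigma\langle g-v,\hat\theta-x\rangle-|\hat\theta-x|^2\le\sigma^2|g-v|^2 .$$
Minimize over $v$ and take expectations. ∎

**Lemma 6.** Let $T$ be star-shaped about some point.

(a) The function $\ell_T$ is nonincreasing. If $\ell_T(r)\le k$, then
$$H(T\cap B(x,L\rho),\rho)\le3k\log L\qquad(\rho\ge r,\ L\ge2).\tag{2}$$

(b) If $r^2>8\mathfrak M(T,\sigma)$, then $\ell_T(r)\le4r^2/\sigma^2+2$.

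(c) $\mathfrak M(T,\sigma)\ge c\min(\sigma,\operatorname{diam}T)^2$.

*Proof.* (a) Put the center at $0$. For $\lambda\ge1$ we have $T\subset\lambda T$, so $\ell_T(\lambda r)\le\ell_{\lambda T}(\lambda r)=\ell_T(r)$. To get (2), halve the radius $\lceil\log_2L\rceil$ times.

(b) Take $N$ points of $T\cap B(x,2r)$ at mutual distances greater than $r$. An estimator with risk below $r^2/8$ identifies each of them with probability at least $1/2$. Under the uniform prior the mutual information is at most $2r^2/\sigma^2$. Fano's inequality gives $\log N\le4r^2/\sigma^2+2$. A maximal such set is an $r$-net.

(c) The set $T$ contains a segment of length $\min(\sigma,\operatorname{diam}T)/3$. Apply the two-point bound to its endpoints. ∎

## 3. Penalties from optimal transport

Gaussian space can be cut into cells of prescribed masses, each contained in a subdifferential of one convex function. By concentration, a cell of mass $1/N$ lies within about $\sqrt{2\log N}$ of a typical Gaussian vector. This is the idea behind Theorem 2. We first reduce to finitely supported priors.

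**Lemma 7.** Let $T\subset\mathbb R^n$ be nonempty and let $b:T\to[0,\infty)$. Suppose that for every finite $F\subset T$ and every strictly positive probability vector $\pi$ on $F$, some penalty $R$ satisfies
$$\sum_x\pi_x\Delta_R(x)\le\sum_x\pi_xb(x).\tag{3}$$
Then one penalty satisfies $\Delta_R\le b$ on all of $T$.

Suppose in addition that $0\in T$, and that $T$ and $b$ are invariant under $x\mapsto sx$ for all real $s\ne0$. Then for every $\varepsilon>0$ some norm satisfies $\Delta_R\le b+\varepsilon$ on $T$.

*Proof. Finite sets.* Fix $F$. Let $\mathcal U\subset\mathbb R_+^F$ be the set of vectors that dominate $\Delta_R|_F$ for some penalty $R$. It is nonempty and upward closed. It is convex because
$$\partial(\lambda R_1+(1-\lambda)R_2)\supset\lambda\partial R_1+(1-\lambda)\partial R_2 .$$
If $b|_F\notin\overline{\mathcal U}$, separation gives $\pi\ge0$ with $\inf_{u\in\mathcal U}\langle\pi,u\rangle>\langle\pi,b\rangle$. This inequality survives adding a small positive constant to each $\pi_x$, which contradicts (3). So for each $\varepsilon>0$ some penalty has $\Delta_R\le b+\varepsilon$ on $F$.

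*Compactness.* Fix $x_0\in T$. For $f:T\to\mathbb R$ and $F\subset T$ put
$$S_{x,F}(f)=\{v:\langle v,y-x\rangle\le f(y)-f(x)\ \text{ for all }y\in F\}.$$
For finite $F\ni x_0$ and $0<\varepsilon\le1$, consider the conditions
$$f(x_0)=0,\qquad \mathbb E\operatorname{dist}^2(g,S_{x,F}(f))\le b(x)+\varepsilon\quad(x\in F).\tag{4}$$
By Jensen's inequality, they force $S_{x,F}(f)$ to contain a vector of length at most $\sqrt{b(x)+1}$. Hence, for $x\in F$,
$$|f(x)|\le M_x:=|x-x_0|\sqrt{1+\max(b(x),b(x_0))}.$$

The solutions of (4) in the compact space $\prod_{x\in T}[-M_x,M_x]$ form a nonempty set: take $f=R-R(x_0)$ on $F$ and $f=0$ elsewhere. This set is closed and convex, by Fatou's lemma and because $f\mapsto\operatorname{dist}(g,S_{x,F}(f))$ is lower semicontinuous and convex. As $F$ and $\varepsilon$ vary, these sets have the finite intersection property.

Each $S_{x,T}(f)$ is the intersection of a decreasing sequence of sets $S_{x,F}(f)$ with $F$ finite. By monotone convergence, the intersection of all the solution sets is therefore
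$$\mathcal X=\{f:\ f(x_0)=0,\ \ \mathbb E\operatorname{dist}^2(g,S_{x,T}(f))\le b(x)\ \text{ for all }x\in T\}.$$
So $\mathcal X$ is nonempty, compact and convex. For $f\in\mathcal X$ define
$$R(y)=\sup\{f(x)+\langle v,y-x\rangle:\ x\in T,\ v\in S_{x,T}(f)\}.$$
Then $R=f$ on $T$ and $S_{x,T}(f)\subset\partial R(x)$, so $\Delta_R\le b$.

*Norms.* Take $x_0=0$. The maps $(U_sf)(x)=f(sx)/|s|$ are continuous, linear and commuting. They preserve $\mathcal X$, since $S_{x,T}(U_sf)=\operatorname{sign}(s)S_{sx,T}(f)$. The Markov–Kakutani theorem gives a common fixed point $f$.

For $v\in S_{x,T}(f)$, taking $y=0$ and $y=2x$ shows that $\langle v,x\rangle=f(x)$. Thus $R$ is the support function of the symmetric set $\bigcup_xS_{x,T}(f)$, and it is a finite seminorm on $E=\operatorname{span}T$.

The seminorm $R_1(y)=R(P_Ey)+\lambda|P_{E^\perp}y|$ satisfies $\Delta_{R_1}\le b+\mathbb E(|g|-\lambda)_+^2$ on $T$. Also, $\Delta_{R_1}$ is bounded, because $R_1$ is Lipschitz. Adding $\delta|y|$ gives a norm and increases $\sqrt{\Delta}$ by at most $\delta$. Take $\lambda$ large and then $\delta$ small. ∎

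The next lemma is the classical solution of semi-discrete optimal transport [1].

**Lemma 8.** Let $\mu$ be a centered, absolutely continuous probability measure, and let $\pi$ be a positive probability vector on a finite set $F$. There are numbers $h_x$ and a penalty $R$ such that the cells
$$G_x=\{v:\langle v,x\rangle-h_x\ge\langle v,y\rangle-h_y\ \text{ for all }y\in F\}$$
satisfy $\mu(G_x)=\pi_x$ and $G_x\subset\partial R(x)$.

*Proof.* Consider
$$\Psi(h)=\int\max_x(\langle v,x\rangle-h_x)\,d\mu(v)+\sum_x\pi_xh_x .$$
It is unchanged by adding a constant to $h$. When $\min h=0$, it is at least $(\min\pi)(\max h)$. So it attains its minimum. Ties have measure zero, so its partial derivatives are $\pi_x-\mu(G_x)$, and these vanish at the minimum. Let $R$ be the conjugate of $v\mapsto\max_x(\langle v,x\rangle-h_x)$. ∎

The key observation is that, within one subspace, the cell containing $v$ depends only on the projection of $v$ onto that subspace.

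**Lemma 9.** Let $F$ be partitioned into nonempty classes $F_i\subset V_i$, where the $V_i$ are affine subspaces. Let $P_i$ be the orthogonal projection onto the direction space of $V_i$, and let $q_i=\pi(F_i)$. Let $R$ be given by Lemma 8 with $\mu=\gamma$.

For each $i$ there are random vectors $X\sim\pi(\cdot\mid F_i)$, $z\sim\gamma$ and $v\in\partial R(X)$ such that $X$ is a function of $P_iz$ and
$$\mathbb E|v-z|^2\le2\log(1/q_i).$$

*Proof.* Let $\nu$ be $\gamma$ conditioned on $\bigcup_{x\in F_i}G_x$. Its density with respect to $\gamma$ is at most $1/q_i$. Let $v=\mathcal T(z)$, with $\mathcal T$ the triangular map for $\nu$ and $P_i$, and let $X$ be the label of the cell containing $v$.

Almost surely, $X$ is the unique maximizer of $\langle v,x\rangle-h_x$ over $F_i$. Differences of points of $F_i$ lie in $\operatorname{ran}P_i$. So $X$ is a function of $P_iv$, and hence of $P_iz$. ∎

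We will use the following decoupling three times. Suppose that $z\sim\gamma$, that $v\in\partial R(X)$, and that $X$ is a function of $Pz$, where $P$ is an orthogonal projection of rank at most $d$. Let $z'\sim\gamma$ be independent of everything else. Then
$$g=z+P(z'-z)\tag{5}$$
is standard Gaussian and independent of $X$. Since $g-v=Pz'-Pz+(z-v)$,
$$\mathbb E\Delta_R(X)\le\mathbb E|g-v|^2\le d+\Big(\sqrt d+\sqrt{\mathbb E|v-z|^2}\Big)^2.\tag{6}$$

**Proof of Theorem 2.** Let $b_i$ be the claimed bound for $V_i$. On $T=\bigcup V_i$ put $b(x)=\min\{b_i:x\in V_i\}$. The minimum is attained, because only finitely many $w_i$ lie below any given level.

Given $F$ and $\pi$, assign each $x\in F$ to a minimizing index. Lemma 9 and (6) give
$$\sum_x\pi_x\Delta_R(x)\le\sum_iq_i\Big[(2+1/\eta)d_i+2(1+\eta)\log\frac1{q_i}\Big].$$
If all $d_i=0$, the bracket can be replaced by $2\log(1/q_i)$. Gibbs' inequality gives $\sum q_i\log(1/q_i)\le\sum q_iw_i$. Thus (3) holds, and Lemma 7 finishes the proof. ∎

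## 4. From local to global entropy

Iterating a local entropy bound costs a factor equal to the number of scales. To avoid this loss, we remove a subspace so that the local entropy of what remains decays geometrically.

The following lemma says that slowly growing entropy forces a large, nearly flat piece. Its proof combines Maurey's sampling argument, the logarithmic bound for approximately convex sets (compare [6]), and the Hermite linearization familiar from Pisier's work on $K$-convexity.

**Lemma 10.** There is a universal $c_1>0$ with the following property. Let $D\subset B$ be compact and convex. Suppose that
$$0<p:=H(D,1/4)\le h,\qquad H(D,\varepsilon)\le h,\qquad 0<\varepsilon\le c_1(p/h)^2 .$$
Then there is an affine subspace $E$ of dimension $j\in[cp,2p]$ such that, for all $0<t<1$,
$$\sqrt j\ \operatorname{vol}_j\big((D+2t^2B)\cap E\big)^{1/j}\ge c\,t\,p/h .$$

*Proof.* Note that $h\ge p\ge\log2$. Let $S\subset D$ be an $\varepsilon$-net with at most $e^h$ points; such a net exists because the centers of a cover can be projected onto $D$.

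Choose a linear map $\Gamma$ into $\mathbb R^m$, with $m=\lceil Ch\rceil$, that preserves up to a factor $2$ the lengths of all vectors
$$x,\qquad x-y,\qquad (x+y)/2-z\qquad(x,y,z\in S).$$

*Step 1: $\Gamma$ is almost Lipschitz on $\operatorname{conv}S$.* Work in the Hilbert norm $(|x|^2+|\Gamma x|^2)^{1/2}$. Points of $S$ have norm at most $3$, and midpoints of pairs in $S$ are within $3\varepsilon$ of $S$. By induction, averages of $2^l$ points of $S$ are within $3l\varepsilon$ of $S$.

By independent sampling, every point of $\operatorname{conv}S$ is within $3\cdot2^{-l/2}$ of such an average. Take $l=\lceil2\log_2(1/\varepsilon)\rceil$. Then every point of $\operatorname{conv}S$ is within $\delta:=3(l+1)\varepsilon\le C\sqrt\varepsilon$ of $S$. Consequently,
$$|\Gamma(x-y)|\le2|x-y|+6\delta\qquad(x,y\in\operatorname{conv}S).\tag{7}$$

*Step 2: linearization.* The set $S$ contains at least $e^p$ points that are $1/8$-separated. For $g\sim N(0,I_m)$, let $f(g)\in S$ maximize $\langle g,\Gamma s\rangle$. Put
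$$\bar f=\mathbb Ef(g),\qquad A=\mathbb E[f(g)g^{\mathsf T}].$$
Sudakov's and Bessel's inequalities give, for a universal $c_0\le1$,
$$\operatorname{tr}(\Gamma A)\ge c_0\sqrt p,\qquad|\Gamma A|\le2 .$$

For an orthogonal projection $\Pi$ of $\mathbb R^m$ and an independent copy $g'$ of $g$, define
$$f_{t,\Pi}(g)=\mathbb E_{g'}f\big(t\Pi g+(I-t^2\Pi)^{1/2}g'\big)\in\operatorname{conv}S .$$
This operation conditions $f$ on $\Pi g$ and then multiplies the Hermite component of degree $l$ by $t^l$. Since $|f|\le1$,
$$f_{t,\Pi}(g)=\bar f+tA\Pi g+e(g),\qquad\mathbb E|e(g)|^2\le t^4,\tag{8}$$
where $e$ is orthogonal to all affine functions.

*Step 3: $A$ has many large singular values.* Let $j=\lceil c_0^2p/16\rceil$, so that $cp\le j\le\min(2p,m)$. Let $\Pi$ project onto the orthogonal complement of the top $j-1$ right singular vectors of $A$. Then
$$\operatorname{tr}\big(\Gamma A(I-\Pi)\big)\le2\sqrt{j-1}\le c_0\sqrt p/2,$$
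and therefore
$$|\Gamma A\Pi|\ge\beta:=\tfrac12c_0\sqrt{p/m}.$$

Apply (7) to $f_{t,\Pi}(g)$ and $\bar f$, take $L^2$ norms, and use (8):
$$t\beta\le2t|A\Pi|+2t^2+6\delta .$$
If $c_1$ is small enough, then $\delta\le\beta^2/192$. The choice $t=\beta/8$ gives $|A\Pi|\ge\beta/4$. So the $j$th singular value of $A$ satisfies
$$s_j\ge\frac{\beta}{4\sqrt m}\ge\frac{c\sqrt p}{h}.$$

*Step 4: volume.* Now let $\Pi$ project onto the top $j$ right singular vectors, let $t\in(0,1)$ be arbitrary, and put $E=\bar f+\operatorname{ran}(A\Pi)$.

By (8), the Gaussian vector $\bar f+tA\Pi g$ lies in $D+2t^2B$ with probability at least $3/4$. Its density on $E$ is at most $(\sqrt{2\pi}\,ts_j)^{-j}$. Hence $\operatorname{vol}_j((D+2t^2B)\cap E)\ge(ts_j)^j$, which proves the lemma. ∎

**Proof of Theorem 3.** Assume first that $K$ is compact. Put $K^+=K+rB$ and $a=r/\sqrt k$. Choose an affine subspace $W$ for which
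$$a^{-\dim W}\operatorname{vol}_{\dim W}(K^+\cap W)$$
is at least half of its supremum over all affine subspaces. Points have volume $1$. Let $V$ be the direction space of $W$, and write
$$d=\dim V,\qquad Q=K^+\cap W,\qquad P=P_{V^\perp},\qquad K_1=PK .$$

*Step 1: $d\le Ck$.* Suppose $d\ge1$. By the choice of $W$, every section of $Q$ of codimension $j$ has volume at most $2a^{-j}\operatorname{vol}_dQ$. By Fubini's theorem, every $j$-dimensional orthogonal projection of $Q$ within $W$ has volume at least $a^j/2$.

Let $\mathcal E$ be a Milman ellipsoid of $Q$, with semiaxes $\alpha_1\ge\dots\ge\alpha_d$. Take $j=\lceil d/2\rceil$ and project onto the $j$ shortest axes, all of which have length at most $\alpha_j$. This gives
$$a^j/2\le e^{Cd}(C\alpha_j/\sqrt j)^j .$$
So $\mathcal E$ contains a $j$-dimensional ball of radius $\rho=ca\sqrt d$. This ball is covered by $e^{Cd}$ translates of $Q$. Each resulting piece lies in a translate of a set of the form $(K\cap B(x,\rho+r))+rB$.

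Let $\varepsilon<1/2$. If $\varepsilon\rho\ge r$, cover the pieces by balls of radius $2\varepsilon\rho$ using (2). Comparing $j$-dimensional volumes gives
$$\tfrac d2\log\tfrac1{2\varepsilon}\le Cd+3k\log\tfrac2\varepsilon .$$
For a small enough universal $\varepsilon$, this implies $d\le Ck$. If instead $\varepsilon\rho<r$, then $c\varepsilon\sqrt{d/k}<1$, and again $d\le Ck$.

*Step 2: sections of $K_1+rB$ are small.* Let $E\subset V^\perp$ be an affine subspace of dimension $j\ge1$. Put $D=(K_1+rB)\cap E$, which is contained in $PK^+$, and $\lambda=j/(d+j)$.

The set $(1-\lambda)Q+\lambda(K^+\cap P^{-1}D)$ lies in a $(d+j)$-dimensional affine section of $K^+$. It projects under $P$ onto a translate of $\lambda D$, and each fiber contains a translate of $(1-\lambda)Q$. By the choice of $W$,
$$\lambda^j(1-\lambda)^d\operatorname{vol}_jD\le2a^j,$$
where $0^0=1$. Since $(1-\lambda)^{-d}\le e^j$,
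$$\operatorname{vol}_j\big((K_1+rB)\cap E\big)^{1/j}\le2ea\,(d+j)/j .\tag{9}$$

*Step 3: $K_1$ inherits the local entropy bound.* We claim that
$$H(K_1\cap B(x,L\rho),3\rho)\le C_2k\log L\qquad(x\in V^\perp,\ \rho\ge r,\ L\ge2).\tag{10}$$
Put $Z=K\cap P^{-1}B(x,L\rho)$, $Q'=P_VZ$ and $\varepsilon=1/L$. We may assume that $Z$ is nonempty.

The set $Q'$ is covered by $(6/\varepsilon)^d$ translates of $-\varepsilon Q'$. To see this, work in its affine hull. Averaging $\operatorname{vol}(Q'\cap(2z-Q'))$ over $z\in Q'$ gives a choice of origin for which $Q''=Q'\cap(-Q')$ has volume at least $2^{-d}\operatorname{vol}Q'$. Take a maximal disjoint family of translates of $\frac\varepsilon2Q''$ centered in $Q'$. It has at most $(6/\varepsilon)^d$ members, and the corresponding translates of $\varepsilon Q''\subset-\varepsilon Q'$ cover $Q'$.

Thus for each $y\in Z$ there is $y'\in Z$ such that $P_V(y+\varepsilon y')$ is one of $(6L)^d$ fixed points. The point
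$$y''=\frac{y+\varepsilon y'}{1+\varepsilon}\in Z$$
then lies in one of $(6L)^d$ fixed fibers of $P_V$, and $|Py''-Py|\le2\rho$. Each such fiber of $Z$ lies in a ball of radius $L\rho$. Covering the fibers by (2) and projecting proves (10).

*Step 4: geometric decay.* Work in $V^\perp$. Let $\rho=\lambda r$ with $\lambda\ge12$, and put
$$D=K_1\cap B(x,\rho),\qquad p=H(D,\rho/4),\qquad h=C_2k\log\lambda .$$
By (10), $p\le Ck$ and $p\le H(D,3r)\le h$. We claim that
$$p\le Ck\lambda^{-1/4}.\tag{11}$$

Assume $p>0$. If $3/\lambda>c_1(p/h)^2$, then $p\le Ck\lambda^{-1/2}\log\lambda$, and (11) follows.

Otherwise, apply Lemma 10 to $(D-x)/\rho$ with $\varepsilon=3/\lambda$ and $t=(2\lambda)^{-1/2}$, so that $2t^2\rho=r$. Compare its conclusion with (9), using $cp\le j\le Ck$:
$$c\,r\sqrt\lambda\;p/h\le Cr\sqrt{k/p}.$$
This gives $(p/k)^{3/2}\le C\lambda^{-1/2}\log\lambda$, and (11) follows again.

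Start from a ball of radius $12r\cdot4^I$ containing $K_1$, and apply (11) at each successive scale:
$$H(K_1,3r)\le Ck\sum_{i\ge0}(12\cdot4^i)^{-1/4}\le Ck .$$

*Unbounded sets.* Apply the compact case to $K\cap lB$ for large integers $l$. Pass to a subsequence along which the subspaces converge to some $V$. Take finitely many points of $K$ whose projections onto $V^\perp$ are more than $6r$ apart. For large $l$, their projections along the $l$th subspace are also more than $6r$ apart, so there are at most $e^{Ck}$ of them. Hence $H(P_{V^\perp}K,6r)\le Ck$. ∎

## 5. Minimax optimality

**Proof of Theorem 1.** For integers $k\ge1$ put $r_k=\inf\{r>0:\ell_K(r)\le k\}$. Whenever $r_k<\infty$, there is a family $\mathcal V_k$ of at most $e^{Ck}$ *linear* subspaces, each of dimension at most $Ck$, such that every point of $K$ is within $12r_k$ of their union:

- If $r_k>0$, apply Theorem 3 with $r=2r_k$. Take the subspaces $V+\mathbb Rx$, where $x$ ranges over the centers of the cover.
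- If $r_k=0$, a volume bound near a relative interior point gives $\dim K\le k/\log2$. Take the single subspace $\operatorname{span}K$.

Give each member of $\mathcal V_k$ the weight $k+\log\#\mathcal V_k$. Theorem 2 yields one norm $R$ with $\Delta_R\le Ck$ on every member of $\mathcal V_k$, for every $k$. Subspaces are invariant under dilation, so (1) gives
$$\sup_{\theta\in sK}\mathbb E|\hat\theta_R-\theta|^2\le C\inf_k\,(s^2r_k^2+\sigma^2k).$$

Put $r=3\sqrt{\mathfrak M(sK,\sigma)}+\sigma$ and $k=\lceil4r^2/\sigma^2+2\rceil$. Lemma 6(b) gives $\ell_K(r/s)=\ell_{sK}(r)\le k$, so $sr_k\le r$. The risk is therefore at most $C(\mathfrak M(sK,\sigma)+\sigma^2)$. Lemma 6(c) absorbs the term $\sigma^2$. ∎

**Proof of Theorem 5.** *Upper bound.* Put $r=3\sqrt{\mathfrak M(T,\sigma)}+\sigma$. By Lemma 6,
$$r^2\le C\mathfrak M(T,\sigma),\qquad H(T,r)\le C(r^2/\sigma^2)\log(2D/\sigma).$$
Apply Theorem 2 to an $r$-net with equal weights, and use (1).

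*Sharpness.* Take $\sigma=1$ and
$$T=\{t(\epsilon_j2^j)_{j=1}^n:\ 0\le t\le1,\ \epsilon_j=\pm1\}.$$
Here $\log(2D)$ is of order $n$. The estimator $\hat\theta_j=2^{j-n}|Y_n|\operatorname{sign}Y_j$ satisfies
$$|\hat\theta_j-\theta_j|\le2^{j-n}|g_n|+2|\theta_j|\,\mathbf 1\{Y_j\theta_j<0\}.$$
Its risk is at most $C+8\sum_j\theta_j^2e^{-\theta_j^2/2}$. This is bounded, because the $|\theta_j|$ form a geometric progression. So $\mathfrak M(T,1)\le C$.

On the other hand, every $\hat\theta_R$ is a 1-Lipschitz function of $Y$. Take $t=1$ and independent uniform signs. Fix $j$ and condition on all other coordinates of $Y$. Then the $j$th coordinate of $\hat\theta_R$ is $\phi(Y_j)$ for a 1-Lipschitz function $\phi$.

Let $a=2^j$, and let $\xi,\xi'$ be independent standard normals. On the event $1\le\xi'-\xi\le2$,
$$[a-\phi(a+\xi)]+[a+\phi(-a+\xi')]\ge2a-|2a+\xi-\xi'|\ge1 .$$
Up to sign, the two brackets are the errors under the two values of $\epsilon_j$. Each coordinate therefore contributes at least $c$ to the average risk, and the worst-case risk is at least $cn$. ∎

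## 6. Matrices and tensors

For a matrix $X$, let $E$ be the partial isometry in its polar decomposition. Put $U=EE^{\mathsf T}$ and $W=E^{\mathsf T}E$. The subdifferential of the nuclear norm is
$$\partial\|X\|_*=E+\{(I-U)Z(I-W):\|Z\|\le1\}.\tag{12}$$

**Proof of Theorem 4(a).** The model is a symmetric cone contained in $N=\binom{n_1}{s_1}\binom{n_2}{s_2}$ coordinate subspaces. Given a finitely supported prior, apply Lemma 9 to these subspaces. With the resulting $R$, put
$$R'=R+\lambda\|\cdot\|_*,\qquad\lambda=\sqrt2(\sqrt{s_1}+\sqrt{s_2}).$$

Fix a class $i$ and define $g$ by (5). Then $g-v=(z-v)+Z$, where $Z=P_i(z'-z)$ is an $s_1\times s_2$ block of independent $N(0,2)$ entries. Its operator norm has mean at most $\lambda$ and variance at most $2$.

Let $Z_0$ be $Z$ with its singular values truncated at $\lambda$. Then
$$\mathbb E|Z-Z_0|^2\le s_1\mathbb E(\|Z\|-\lambda)_+^2\le2s_1 .$$
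By (12), the matrix $\lambda E+(I-U)Z_0(I-W)$ belongs to $\lambda\partial\|X\|_*$. It is within $3\lambda\sqrt r$ of $Z_0$. Hence
$$\operatorname{dist}(g,\partial R'(X))\le|z-v|+|Z-Z_0|+3\lambda\sqrt r .$$

Since $g$ is independent of $X$, this gives $\mathbb E\Delta_{R'}(X)\le C(\log(1/q_i)+r(s_1+s_2))$. Average over $i$, use $\sum q_i\log(1/q_i)\le\log N$, and apply Lemma 7. ∎

For tensors we need a version of Lemma 9 for curved sets.

**Proposition 11.** Let $T\subset\mathbb R^n$ and let $R_0$ be a finite convex function. Suppose that for each $x\in T$ there are a vector $u_x$ and an orthogonal projection $P_x$ of rank at most $d$ with
$$u_x+(B\cap\ker P_x)\subset\partial R_0(x).\tag{13}$$
Suppose also that $T$ splits into $N$ classes, within each of which $|u_x-u_y|$ and $\|P_x-P_y\|$ are at most $\varepsilon=1/(24n)$. Then the hypothesis (3) of Lemma 7 holds with $b=C(d+\log N+1)$.

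*Proof.* Let $\rho=\sqrt{2n}$, and let $\mu$ be $\gamma$ conditioned on $\rho B$. Then $d\mu/d\gamma\le2$. Given $F$ and $\pi$, take $R$ and the cells $G_x$ from Lemma 8 for this $\mu$.

Fix a class $F_i$, of mass $q_i>0$. Let $(u,P)$ be the pair attached to one of its points, and put $L=\operatorname{ran}P$.

For $x\in F_i$ we have $\mathbb R^n=L\oplus\ker P_x$, because $\|P-P_x\|<1$. Let $M_x$ be the projection onto $L$ along $\ker P_x$. For $y'=y-M_xy$, we have $|Py'|\le\varepsilon|y'|$ and $(I-P)y'=(I-P)y$. Therefore
$$\|I-M_x\|\le2,\qquad\|M_x-P\|\le2\varepsilon .$$

For $v\in G_x\cap\rho B$ define
$$\tilde v=v+5\rho(u_x-u),\qquad\Phi(v)=M_x\tilde v+(I-P)v .$$
On each cell, $\Phi$ is affine with determinant $1$, and $|\Phi(v)-v|\le12\varepsilon\rho=1/\rho$.

We claim that $a=P\Phi(v)=M_x\tilde v$ determines $x$ for almost every $v$. Put $\tilde R=R+5\rho(R_0-\langle u,\cdot\rangle)$. The vector $a-\tilde v$ lies in $\ker P_x$ and has length at most $2|\tilde v|\le4\rho$. By (13),
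$$a+\rho(B\cap\ker P_x)\subset\partial\tilde R(x).$$
So $x$ maximizes $\langle a,y\rangle-\tilde R(y)$ over $y\in F_i$. A tie with $y\ne x$ requires $y-x\in\operatorname{ran}P_x$. In that case $P(y-x)\ne0$, so the tie confines $a$ to a hyperplane of $L$. This proves the claim, and it also shows that $\Phi$ is injective off a null set.

Let $\nu$ be the image under $\Phi$ of $\mu$ conditioned on $\bigcup_{x\in F_i}G_x$. Since $(|\Phi(v)|^2-|v|^2)/2\le5/4$, we have $d\nu/d\gamma\le e^2/q_i$.

Let $\mathcal T$ be the triangular map for $\nu$ and $P$. Put $v=\Phi^{-1}(\mathcal T(z))$, and let $X$ be the label of the cell containing $v$. Then $X\sim\pi(\cdot\mid F_i)$, $X$ is a function of $Pz$, $v\in\partial R(X)$, and
$$\sqrt{\mathbb E|v-z|^2}\le1+\sqrt{4+2\log(1/q_i)} .$$
Apply (6) and average over $i$. ∎

**Proof of Theorem 4(b).** Let $T$ be the model, let $n=p^m$, and let $R_0(X)=\sum_j\|X_{(j)}\|_*$, where $X_{(j)}$ is the $j$th unfolding. Let $E_j,U_j,W_j$ be attached to $X_{(j)}$ as in (12). Note that $W_j\preceq\bigotimes_{l\ne j}U_l$. Regarding each $E_j$ as a tensor, put
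$$u_X=\sum_jE_j,\qquad P_X=\bigotimes_jU_j+\sum_j(I-U_j)\otimes W_j,$$
where $I-U_j$ acts on mode $j$. The summands of $P_X$ are mutually orthogonal projections, of total rank at most $r^m+mpr$.

To check (13), take $Z\in B\cap\ker P_X$. Decompose it orthogonally as $Z=\sum_{J\subset\{1,\dots,m\}}Z_J$, where $Z_J$ is obtained by applying $I-U_j$ on the modes $j\in J$ and $U_j$ on the others. Then $Z_\emptyset=0$.

For $j\in J$, the tensor $Z_J$ is fixed by $(I-U_j)\otimes(I-W_j)$. When $\#J\ge2$, this follows from $W_j\preceq\bigotimes_{l\ne j}U_l$. When $J=\{j\}$, it follows from $P_XZ=0$. Group the $Z_J$ by $j=\min J$. Each group sum has norm at most $1$, so (12) gives (13).

It remains to count classes. Each $E_j$ lies in $T\cap\sqrt rB$. Covering the core tensor and the $m$ factor matrices of a Tucker decomposition gives
$$H(T\cap\sqrt rB,\delta)\le(r^m+mpr)\log(Cm\sqrt r/\delta)\qquad(0<\delta<1).$$
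The pair $(u_X,P_X)$ is a $Cm$-Lipschitz function of $(E_1,\dots,E_m)$ in the metric $\max_j|E_j-E_j'|$. Taking $\delta=c/(mn)$ gives a partition as in Proposition 11, with $\log N\le C_m(r^m+pr)\log p$. Since $T$ is a symmetric cone, Lemma 7 supplies the norm. ∎

## 7. Consequences for variational Gram functions

By [14, Section 2], the square of any norm $R$ is the variational Gram function of the vectorized variable with
$$\mathcal M=\operatorname{conv}\{vv^{\mathsf T}:v\in\partial R(0)\}.$$
The functions $R$ and $R^2$ have the same minimizers under linear constraints. Theorems 2 and 4 therefore give a systematic choice of $\mathcal M$, together with its sample complexity.

Vectorization is necessary. By Danskin's theorem, every subgradient of a convex function $\Omega(X)=\max_{M\in\mathcal M}\operatorname{tr}(XMX^{\mathsf T})$ on $\mathbb R^{n_1\times n_2}$ has its columns in the column space of $X$. At a matrix of rank $r$, this forces $\Delta_{\lambda\Omega}(X)\ge(n_1-r)n_2$ for every $\lambda>0$.

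Comparing with (12) at a rank-one matrix also shows that the squared nuclear norm is not of this form when $n_1,n_2\ge2$. This answers negatively the last question of [14], whether every squared left unitarily invariant norm is a variational Gram function.
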